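\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[text={6.5in,9in},centering,letterpaper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\SLC}{\operatorname{SL}(2,\mathbb{C})}
\newcommand{\su}{\operatorname{SU}(2)}
\newcommand{\HP}{\mathit{HP}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\vol}{\operatorname{vol}}
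\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title{Murphy's law for character varieties and $\SLC$ Floer homology of knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed subvariety of an algebraic torus, defined over $\Qb$, is a union of connected components of the relative $\SLC$ character variety of a hyperbolic knot in $S^3$. The same holds for character varieties of hyperbolic integral homology spheres. The character scheme of a knot need not be reduced, which disproves a conjecture of L\^e and Tran. We also show that the integral cohomology of any smooth quasi-projective variety over $\Qb$ is, up to a shift, a direct summand of the sheaf-theoretic $\SLC$ Floer cohomology of a hyperbolic knot. In particular, this Floer cohomology can contain arbitrary torsion.
\end{abstract}

\maketitle

\section{Introduction}

Abouzaid and Manolescu \cite{AM} attached to a closed oriented three-manifold $Y$ a perverse sheaf $P^\bullet(Y)$ on the variety $X_{irr}(Y)$ of irreducible $\SLC$ characters. Its hypercohomology $\HP^*(Y)$ serves as instanton Floer cohomology with complex gauge group. C\^ot\'e and Manolescu \cite{CM} developed a version for knots. They fix the trace $\tau\in(-2,2)$ of the meridian, and obtain a perverse sheaf $P^\bullet_\tau(K)$ on the relative character variety $X^\tau_{irr}(K)$, with hypercohomology $\HP^*_\tau(K)$.

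In the examples of \cite{CM} where these groups are computed, the character varieties consist of points and copies of $\C^*$, and the groups are free Abelian. The computations start from two hypotheses on the character scheme $\X(K)$ of the knot complement: that it is one-dimensional, and that it is reduced. The first can fail, even for hyperbolic knots \cite{CL, PP}. L\^e and Tran conjectured that the second always holds \cite[Conjecture 2]{LT}; the problem is recorded as open in \cite[Section 5.2]{CM} and in \cite{DKS}. More broadly, one would like to know how complicated the character variety of a knot, and the Floer cohomology built on it, can be.

The closest result in this direction is due to Kapovich and Millson \cite{KM17}. They proved that representation schemes of closed three-manifolds have arbitrary singularities, up to smooth factors. This is an instance of ``Murphy's law'' in the sense of Mn\"ev and Vakil \cite{Mnev, Vakil}. However, their manifolds contain two-sided projective planes. The construction says nothing about knots, homology spheres, or hyperbolic manifolds, and Floer cohomology is not defined for the manifolds it produces.

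The purpose of this paper is to prove a universality theorem for hyperbolic knots in $S^3$ and for hyperbolic homology spheres. It describes entire connected components, involves no smooth factors, and in the transverse case identifies the perverse sheaf.

Fix Laurent polynomials $f_1,\dots,f_s\in\Qb[z_1^{\pm1},\dots,z_n^{\pm1}]$, and let $Z$ be an open and closed subscheme of their zero scheme in $(\C^*)^n$. We say that $Z$ is \emph{cut out transversely} if $df_1,\dots,df_s$ are linearly independent at every point of $Z$. We call $\tau\in\C$ \emph{admissible} if
$$\tau^2\notin\{0,1,2,3,4\}.$$
Script letters will denote schemes, and roman letters the underlying varieties.

\begin{theorem}\label{thm:main}
For every $Z$ as above, there is a hyperbolic knot $K\subset S^3$ with the following properties, for all admissible $\tau$.
\begin{enumerate}[(i)]
\item $Z$ is isomorphic to a closed subscheme of $\X^\tau_{irr}(K)$ whose underlying set is a union of connected components. In particular, the variety $Z_{red}$ is open and closed in $X^\tau_{irr}(K)$.
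\item Suppose that $Z$ is cut out transversely, and has dimension $d$. Then $Z$ is an open subscheme of $\X^\tau_{irr}(K)$. If moreover $\tau\in(-2,2)$, then $P^\bullet_\tau(K)|_Z\cong\Z_Z[d]$, so that $H^{*+d}(Z;\Z)$ is a direct summand of $\HP^*_\tau(K)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:closed}
For every $Z$ as above, there is a hyperbolic integral homology sphere $Y$ such that (i) and (ii) hold for $\X_{irr}(Y)$, $P^\bullet(Y)$ and $\HP^*(Y)$.
\end{theorem}

One cannot ask for $Z$ to be an open subscheme in (i). Indeed, $\X^\tau_{irr}(K)$ is locally the critical locus of a function, so its isolated points are complete intersections. This rules out, for example, $\operatorname{Spec}\C[x,y]/(x,y)^2$.

Here are three consequences. The first is Murphy's law for the underlying varieties.

\begin{corollary}\label{cor:murphy}
Let $V$ be a variety defined over $\Qb$, possibly reducible, and let $x\in V(\C)$. Some Zariski neighborhood of $x$ is isomorphic to an open and closed subvariety of $X^\tau_{irr}(K)$, for a hyperbolic knot $K$ and all admissible $\tau$. It is also isomorphic to an open and closed subvariety of $X_{irr}(Y)$, for a hyperbolic homology sphere $Y$. The analytic germ of $V\times\C$ at $(x,0)$ is a germ of the full character variety $X(K)$.
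\end{corollary}

\begin{corollary}\label{cor:nonreduced}
For every $j\geq1$, there is a hyperbolic knot $K\subset S^3$ such that $\X(K)$ has a one-dimensional irreducible component of multiplicity at least $j$. In particular, the conjecture of L\^e and Tran is false.
\end{corollary}

By \cite{PS}, it follows that the Kauffman bracket skein algebra of a knot complement, at the parameter $-1$, can have nonzero nilpotent elements.

\begin{corollary}\label{cor:floer}
Let $V$ be a smooth, connected, quasi-projective variety defined over $\Qb$. There are an integer $d$, a hyperbolic knot $K$ and a hyperbolic homology sphere $Y$ such that $H^{*+d}(V;\Z)$ is a direct summand of $\HP^*(Y)$, and of $\HP^*_\tau(K)$ for all admissible $\tau\in(-2,2)$. In particular, every finite Abelian group occurs as a direct summand of both theories.
\end{corollary}

The main tool is a way of imposing trace equations on a character variety by Dehn surgery.

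\begin{theorem}\label{thm:twist}
Let $K_0\subset S^3$ be a nontrivial knot, and let $\gamma_1,\dots,\gamma_r\in\pi_1(S^3-K_0)$, with $r\geq 1$. There is a hyperbolic knot $K\subset S^3$ such that the closed subscheme
$$\mathscr{Z}=\{\tr\gamma_1=\dots=\tr\gamma_r=0\}\subset\X(K_0)$$
is also a closed subscheme of $\X(K)$. Corresponding representations have the same image and the same meridian trace. For every $\tau\in\C$, the underlying set of the fiber $\mathscr{Z}^\tau$ is open in $X^\tau(K)$.

Similarly, for an integral homology sphere $Y_0$ and $\gamma_1,\dots,\gamma_r\in\pi_1(Y_0)$, there is a hyperbolic integral homology sphere $Y$ such that $\mathscr{Z}\subset\X(Y_0)$ is a closed subscheme of $\X(Y)$ with open underlying set.
\end{theorem}

Here is a sketch of the proofs. We represent the $\gamma_i$ by an unlink, and twist $n_i$ times along its $i$-th component, with $n_i$ divisible by $4$. A traceless matrix in $\SLC$ has order $4$, so the characters in $\mathscr{Z}$ survive the twisting. The difficulty is that they might deform to other characters of the new knot. We show that for generic $n_i$ they do not: the traces of the surgery curves become locally constant. This is a form of Hatcher's argument for the finiteness of boundary slopes \cite{Hatcher}.

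We then take $K_0$ to be a connected sum of trefoils, whose character variety has high-dimensional families coming from bending \cite{Klassen}, \cite[Section 7]{CM}. Inside such a family we cut out an algebraic torus, on which a large class of Laurent polynomials are traces of group elements. The idea of encoding polynomial equations in group-theoretic conditions is taken from Kapovich and Millson \cite{KM98}, although our encoding is different from theirs.

Theorem~\ref{thm:twist} also applies to unitary representations.

\begin{theorem}\label{thm:unitary}
Every closed, stably parallelizable manifold (for example, every exotic sphere) is diffeomorphic to a union of connected components of the $\su$ character variety of a hyperbolic integral homology sphere.
\end{theorem}

We remark that our methods control only some of the components of the character variety. In particular, we obtain summands of Floer cohomology and do not compute the whole group. The following questions remain.

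\begin{question}
Which affine varieties, other than subvarieties of tori, are components of $X^\tau_{irr}(K)$ for some knot $K$?
\end{question}

\begin{question}
Does the critical locus of every polynomial over $\Qb$ occur locally, as a scheme, in $\X^\tau_{irr}(K)$ for some knot $K$?
\end{question}

The paper is organized as follows. Section~\ref{sec:prep} recalls what we need about character schemes and the perverse sheaf. In Section~\ref{sec:twist} we prove Theorem~\ref{thm:twist}, and in Section~\ref{sec:sheaf} we determine the effect of twisting on the perverse sheaf. Section~\ref{sec:trefoils} is devoted to connected sums of trefoils. Theorems~\ref{thm:main} and \ref{thm:closed} and their corollaries are proved in Section~\ref{sec:proofs}, and Theorem~\ref{thm:unitary} in Section~\ref{sec:unitary}.

\section{Preparatory material}\label{sec:prep}

We state the facts in this section for knots. They hold for closed manifolds as well, after deleting all mention of the knot and of $\tau$; see \cite{AM}.

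\subsection{Character schemes}
The character scheme $\X(K)$ is the GIT quotient of the representation scheme $\operatorname{Hom}(\pi_1(S^3-K),\operatorname{SL}_2)$. The relative scheme $\X^\tau(K)$ is its fiber over $\tau$ under the trace of the meridian. Since $\operatorname{SL}_2$ is linearly reductive, taking the quotient commutes with imposing equations given by invariant functions. It also takes open and closed subschemes to open and closed subschemes.

Suppose that $\tau=m+m^{-1}\neq\pm2$, and let $o$ be a meridian. Then $\X^\tau(K)$ is also the quotient, by the diagonal torus $D\subset\SLC$, of the scheme of representations with $\rho(o)=\diag(m,m^{-1})$.

\subsection{Clean intersections}\label{sec:clean}
We recall the setup of \cite[Sections 3 and 4]{CM}. Choose a Heegaard splitting of $S^3$ of genus $g\geq6$, whose surface meets $K$ in two points and cuts it into two trivial arcs. Let $\Sigma$ be the resulting twice-punctured surface. For $\tau\neq\pm2$, the variety $X^\tau_{irr}(\Sigma)$ is smooth and has a holomorphic symplectic form $\omega$. The two handlebodies give complex Lagrangians $L_0,L_1$, whose scheme-theoretic intersection is $\X^\tau_{irr}(K)$. The intersection is clean exactly where this scheme is smooth.

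For $\tau\in(-2,2)$, each $L_i$ has a unique spin structure, and $P^\bullet_\tau(K)$ is the perverse sheaf that Bussi \cite{Bussi} associates to the pair $(L_0,L_1)$. Its isomorphism class does not depend on the splitting.

Each $L_i$ is the quotient by $\operatorname{PSL}(2,\C)$ of the irreducible locus in $\SLC^g\times\mathfrak{C}^\tau$, where $\mathfrak{C}^\tau$ is the conjugacy class with trace $\tau$. The factors have invariant holomorphic volume forms. Hence $L_i$ has a nowhere vanishing holomorphic volume form $\vol_i$, which we can take to depend holomorphically on $\tau$.

Let $Q\subset L_0\cap L_1$ be an open subset along which the intersection is clean, of dimension $d$. The form $\omega$ pairs $TL_0/TQ$ perfectly with $TL_1/TQ$. Given a basis $e$ of $T_xQ$, extend it to bases $(e,h)$ of $T_xL_0$ and $(e,h')$ of $T_xL_1$, and set
\begin{equation}\label{eq:sigma}
\sigma_Q(e)=\frac{\vol_0(e,h)\,\vol_1(e,h')}{\det\bigl(\omega(h_j,h'_k)\bigr)}.
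\end{equation}
This is independent of $h$ and $h'$, and defines a nowhere vanishing section of the square of the canonical bundle of $Q$. Its square roots form a double cover of $Q$. Let $\epsilon_Q$ be the associated local system with stalk $\Z$.

\begin{lemma}\label{lem:clean}
For $\tau\in(-2,2)$ we have $P^\bullet_\tau(K)|_Q\cong\epsilon_Q[d]$. This holds for any choice of nowhere vanishing holomorphic volume forms on $L_0$ and $L_1$.
\end{lemma}

\begin{proof}
This is the standard description of the perverse sheaf on a clean intersection; see \cite[Section 6]{AM}, or apply \cite[Theorem 6.9]{BBDJS} to the critical chart given by the zero function on $Q$. It says that $P^\bullet_\tau(K)|_Q[-d]$ is the local system associated to the isomorphisms $K_{L_0}^{1/2}\otimes K_{L_1}^{1/2}\to K_Q$ whose square is the isomorphism $K_{L_0}\otimes K_{L_1}\to K_Q^{\otimes2}$ induced by $\omega$. A volume form on $L_i$ determines a trivial square root of $K_{L_i}$, which must be the unique spin structure. In these trivializations, the isomorphisms in question are the square roots of $\sigma_Q$.
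\end{proof}

\section{Imposing equations by twisting}\label{sec:twist}

Let $E$ be a compact, connected, oriented three-manifold whose boundary consists of tori $T_0,\dots,T_r$. Fix a basis $(\mu_i,\lambda_i)$ of each $\pi_1(T_i)$. The torus $T_0$ will be the boundary of the knot; in the closed case it is omitted throughout.

\subsection{Orders of eigenvalues}
Let $\widetilde R$ be the variety of tuples $(\rho,\ell_0,\dots,\ell_r)$, where $\rho:\pi_1(E)\to\SLC$ is a representation and $\ell_i\subset\C^2$ is a line preserved by $\rho(\pi_1(T_i))$. Commuting matrices have a common eigenvector, so every $\rho$ lifts to $\widetilde R$. The eigenvalues $m_i$ and $l_i$ of $\mu_i$ and $\lambda_i$ on $\ell_i$ are nowhere vanishing regular functions on $\widetilde R$.

Given an irreducible curve in $\widetilde R$ and a point $x$ of its smooth projective model, we define the \emph{order vector}
$$(a_i,b_i)_{0\leq i\leq r}=(\ord_x m_i,\ \ord_x l_i)_{0\leq i\leq r}\in\Q^{2r+2}.$$
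We give $\Q^{2r+2}$ the symplectic form $\beta=\sum_i\pm\, da_i\wedge db_i$, where the $i$-th sign is the intersection number of $\mu_i$ and $\lambda_i$ on $\partial E$.

The following lemma is the counterpart for eigenvalues of the main result of \cite{Hatcher}; compare \cite{Tillmann}. The first step of its proof goes back to \cite{NZ} and \cite{CCGLS}.

\begin{lemma}\label{lem:isotropic}
All order vectors lie in a finite union of isotropic subspaces of $(\Q^{2r+2},\beta)$.
\end{lemma}

\begin{proof}
Let $W\subset\widetilde R$ be a smooth, irreducible, locally closed subvariety. We first show that the form
$$\Omega=\sum_i\pm\, d\log m_i\wedge d\log l_i$$
vanishes on $W$. A tangent vector $\xi$ gives the cocycle $u_\xi(g)=(\partial_\xi\rho(g))\rho(g)^{-1}$, with values in the adjoint representation. For two tangent vectors, the class $\tr(u_\xi\cup u_{\xi'})\in H^2(E;\C)$ evaluates to zero on $[\partial E]$. To evaluate it on $T_i$, conjugate the family holomorphically, near the given point, so that $\ell_i$ is the first coordinate axis. This changes the cocycles by coboundaries. Now $\rho$, $u_\xi$ and $u_{\xi'}$ are upper triangular on $\pi_1(T_i)$, so only their diagonal entries contribute to the trace. Thus $T_i$ contributes $\pm2\,(d\log m_i\wedge d\log l_i)(\xi,\xi')$. Summing over $i$ gives $\Omega|_W=0$.

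By resolution of singularities, $W$ has a smooth projective compactification $\overline W$ whose boundary is a simple normal crossing divisor $\bigcup_jD_j$. Let $\nu_j\in\Q^{2r+2}$ list the orders of the $m_i$ and $l_i$ along $D_j$. Suppose that $D_j$ and $D_k$ meet, and have local equations $w_j$ and $w_k$. The coefficient of $d\log w_j\wedge d\log w_k$ in $\Omega$, at a point of $D_j\cap D_k$, is $\beta(\nu_j,\nu_k)$. Hence $\beta(\nu_j,\nu_k)=0$. It follows that the vectors $\nu_j$ of any collection of divisors with a common point span an isotropic subspace. There are finitely many such collections.

Consider a curve whose generic point lies in $W$. Its smooth projective model maps to $\overline W$. The order vector at $x$ is a linear combination of the $\nu_j$ for which $D_j$ contains the image of $x$, so it lies in one of the subspaces above. Since $\widetilde R$ is a finite union of subvarieties such as $W$, the lemma follows.
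\end{proof}

\subsection{Generic fillings}
For $\mathbf{n}=(n_1,\dots,n_r)\in\Z^r$, let $E(\mathbf n)$ be the result of filling each $T_i$, $i\geq1$, along the slope $\mu_i\lambda_i^{n_i}$.

\begin{proposition}\label{prop:freeze}
There is a nonzero polynomial $\Phi\in\Q[n_1,\dots,n_r]$ with the following property. If $\Phi(\mathbf n)\neq0$, then for every $\tau\in\C$ the functions $\tr\rho(\lambda_1),\dots,\tr\rho(\lambda_r)$ are locally constant on the variety of representations of $\pi_1(E(\mathbf n))$ with $\tr\rho(\mu_0)=\tau$.
\end{proposition}

\begin{proof}
Let $\Lambda$ be one of the subspaces from Lemma~\ref{lem:isotropic}. Intersect it with $\{a_0=0\}$, and project to $\Q^{2r}$ by forgetting $(a_0,b_0)$. The result is isotropic, so it lies in a Lagrangian subspace $\Lambda'\subset\Q^{2r}$. Let $\Phi_\Lambda(\mathbf n)$ be the determinant, in a fixed basis, of the map
$$\Lambda'\longrightarrow\Q^r,\qquad(a,b)\longmapsto(a_i+n_ib_i)_{1\leq i\leq r}.$$
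The coefficient of $\prod_{i\in I}n_i$ in $\Phi_\Lambda$ is the determinant of the functions $b_i$ ($i\in I$) and $a_i$ ($i\notin I$) on $\Lambda'$. Every Lagrangian subspace is transverse to one of the $2^r$ coordinate Lagrangians \cite[\S41]{Arnold}, so some coefficient is nonzero. We let $\Phi=\prod_\Lambda\Phi_\Lambda$.

Suppose that $\Phi(\mathbf n)\neq0$ and that some $\tr\rho(\lambda_j)$ is not locally constant. Then it is nonconstant on an irreducible curve of representations of $\pi_1(E(\mathbf n))$ with $\tr\rho(\mu_0)=\tau$. Choose an irreducible curve in $\widetilde R$ which dominates this one. On it, $m_0$ is constant, $l_j$ is nonconstant, and $m_il_i^{n_i}=1$ for all $i\geq1$. At a zero of $l_j$, the order vector satisfies
$$a_0=0,\qquad b_j\neq0,\qquad a_i+n_ib_i=0\quad(i\geq1).$$
This forces $\Phi_\Lambda(\mathbf n)=0$ for some $\Lambda$, a contradiction.
\end{proof}

\subsection{Choosing the surgery curves}
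To make our examples hyperbolic, we use Kawauchi's theorem on almost identical imitations \cite[Theorem 1.1]{Kawauchi}. For a nonempty link $J$ in a closed, connected, oriented three-manifold $Y$, it provides a hyperbolic link $J^*\subset Y$ and a map $q:(Y,J^*)\to(Y,J)$ with two properties. First, $q$ takes a tubular neighborhood of $J^*$ diffeomorphically onto one of $J$, and takes exterior to exterior. Second, after deleting any component of $J^*$ and the corresponding component of $J$, the map of pairs $q$ is homotopic to a diffeomorphism.

\begin{lemma}\label{lem:link}
In the setting of Theorem~\ref{thm:twist}, the conjugacy classes of the $\gamma_i$ are represented by the components of a link $c=c_1\cup\dots\cup c_r$ with the following properties. In the case of knots, $c$ is an unlink in $S^3$ and $K_0\cup c$ is hyperbolic. In the closed case, $c$ is hyperbolic and its components have zero pairwise linking numbers.
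\end{lemma}

\begin{proof}
Start with any link $c$ representing the $\gamma_i$. Crossing changes among the $c_i$ do not affect their homotopy classes in the complement of $K_0$. Thus we can make $c$ an unlink or, in the closed case, make its linking numbers zero.

In the closed case, apply Kawauchi's theorem to $c$. The map $q$ preserves linking numbers up to sign, and is homotopic to a diffeomorphism $\psi$ of $Y_0$. We replace $c$ by $\psi(c^*)$.

In the case of knots, apply the theorem to $K_0\cup c$. By the second property, $c^*$ is an unlink and $K_0^*$ is equivalent to $K_0$. By the first, $q$ restricts to a map of degree $\pm1$ from the exterior of $K_0^*$ to that of $K_0$, which is a diffeomorphism on the boundary. This map is surjective on $\pi_1$. Knot groups are Hopfian, so it is an isomorphism on $\pi_1$. By \cite[Theorem 6.1]{Waldhausen}, it is homotopic rel boundary to a diffeomorphism. This extends to a diffeomorphism $\psi:(S^3,K_0^*)\to(S^3,K_0)$, and $\psi(c_i^*)$ is homotopic to $c_i$ in $S^3-K_0$. Again we replace $c$ by $\psi(c^*)$.
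\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twist}]
Take $c$ as in Lemma~\ref{lem:link}. Let $E$ be the exterior of $K_0\cup c$, or of $c$ in the closed case, with the standard meridians and longitudes. By Thurston's Dehn filling theorem \cite{Thurston}, $E(\mathbf n)$ is hyperbolic when all the $|n_i|$ are large. Tuples of large multiples of $4$ are Zariski dense, so we can choose one with $\Phi(\mathbf n)\neq0$.

Since $c$ is an unlink, $E(\mathbf n)$ is the exterior of a knot $K\subset S^3$ with meridian $\mu_0$. In the closed case, $E(\mathbf n)$ is a homology sphere $Y$, because the linking numbers vanish.

Inside the representation scheme of $\pi_1(E)$, the representation scheme of $K_0$ is defined by $\rho(\mu_i)=1$, and that of $K$ by $\rho(\mu_i)\rho(\lambda_i)^{n_i}=1$, for $1\leq i\leq r$. On the subscheme $\{\tr\rho(\lambda_i)=0,\ 1\leq i\leq r\}$, the Cayley--Hamilton theorem gives $\rho(\lambda_i)^2=-1$, and hence $\rho(\lambda_i)^{n_i}=1$. Therefore the two sets of equations agree on this subscheme. Passing to quotients identifies $\mathscr Z$ with the closed subscheme $\{\tr\lambda_1=\dots=\tr\lambda_r=0\}$ of $\X(K)$. By Proposition~\ref{prop:freeze}, its underlying set is open in each $X^\tau(K)$. The closed case is identical.
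\end{proof}

\section{The perverse sheaf after twisting}\label{sec:sheaf}

We keep the notation of Theorem~\ref{thm:twist}, with $K$ as constructed in its proof.

\begin{proposition}\label{prop:sheaf}
Let $\tau\neq\pm2$, and let $T\subset\X^\tau_{irr}(K_0)$ be a smooth open subscheme. Let $Z$ be an open subscheme of $\mathscr Z^\tau\cap T$, along which the differentials of $\tr\gamma_1,\dots,\tr\gamma_r$ on $T$ are linearly independent. Then $Z$ is an open subscheme of $\X^\tau_{irr}(K)$. If $\tau\in(-2,2)$, then
$$P^\bullet_\tau(K)|_Z\cong P^\bullet_\tau(K_0)|_Z[-r].$$
The same statements hold for $Y_0$ and $Y$.
\end{proposition}

\begin{proof}
Take a Heegaard splitting for $K_0$, and project $c$ to its surface $\Sigma$. We can add kinks to adjust the framing, and remove all crossings by stabilizing. Thus we may assume that the $c_i$ are disjoint curves on $\Sigma$, whose surface framings are their longitudes. A splitting for $K$ is then obtained by regluing with the Dehn twists along the $c_i$, raised to the powers $\pm n_i$. Let $\phi$ be the induced symplectomorphism of $X^\tau_{irr}(\Sigma)$. The Lagrangians for $K_0$ and for $K$ are $(L_0,L_1)$ and $(L_0,\phi(L_1))$, respectively. We equip $\phi(L_1)$ with the volume form $\phi_*\vol_1$.

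Near $Z$, write the eigenvalue of $\rho(c_i)$ closest to $\sqrt{-1}$ as $\sqrt{-1}\,e^{\theta_i}$, with $\theta_i$ small. Then $\theta_i$ is holomorphic and is a nonvanishing multiple of $\tr\rho(c_i)$. Since $4$ divides $n_i$, we have
$$\rho(c_i)^{n_i}=\exp(n_i\theta_iH_i),$$
where $H_i$ acts by $+1$ and $-1$ on the two eigenlines of $\rho(c_i)$.

We now use Goldman's description of twist flows \cite{Goldman}. Bending along $c_i$ by $\exp(tH_i)$ is the time $t$ flow of a vector field $v_i$, and $\omega(v_i,\cdot)$ is a nonzero constant multiple of $d\theta_i$. (Indeed, $v_i$ is Poincar\'e dual to the twisted cycle $c_i\otimes H_i$.) This flow preserves all the $\theta_j$. The Dehn twist along $c_i$ acts as bending by $\rho(c_i)$. Hence, near $Z$, the map $\phi$ is the composition of the flows of the $v_i$ for the times $\pm n_i\theta_i$. It fixes $Z$ pointwise, and at $x\in Z$ we have $d\phi(u')=u'+\sum_i\pm n_i\,d\theta_i(u')\,v_i$. Consequently,
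\begin{equation}\label{eq:B}
B(u,u'):=\omega(u,d\phi(u'))=\omega(u,u')+\sum_is_i\,d\theta_i(u)\,d\theta_i(u'),
\end{equation}
where the $s_i$ are nonzero constants.

Since $T$ is smooth, $T_xL_0\cap T_xL_1=T_xT$. Choose a basis $e$ of $T_xZ$, and vectors $y_1,\dots,y_r\in T_xT$ with $d\theta_i(y_j)=\delta_{ij}$. Extend these to bases $(e,y,h)$ of $T_xL_0$ and $(e,y,h')$ of $T_xL_1$. After subtracting combinations of the $y_j$, we may assume that every $d\theta_i$ vanishes on $h$ and on $h'$. By \eqref{eq:B}, the matrix of $B$ in these bases is block diagonal, with blocks
$$0,\qquad\diag(s_1,\dots,s_r),\qquad\bigl(\omega(h_j,h'_k)\bigr).$$
The last two blocks are invertible. Therefore $T_xL_0\cap T_x\phi(L_1)=T_xZ$. The scheme $\X^\tau_{irr}(K)$ thus has the same tangent space at $x$ as its smooth subscheme $Z$, and so coincides with $Z$ near $x$.

The same matrix computes the section \eqref{eq:sigma} for the pair $(L_0,\phi(L_1))$:
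$$\sigma_Z(e)=\frac{\sigma_T(e,y)}{s_1\cdots s_r}.$$
The forms $d\theta_i$ identify the canonical bundle of $Z$ with the restriction of that of $T$. Under this identification, $\sigma_Z$ is a constant multiple of $\sigma_T|_Z$. Hence $\epsilon_Z\cong\epsilon_T|_Z$, and Lemma~\ref{lem:clean} finishes the proof.
\end{proof}

\section{Connected sums of trefoils}\label{sec:trefoils}

Let $\cC\subset\C^*$ be the set of $m$ for which $\tau=m+m^{-1}$ is admissible. Writing $M=m^2$, this means that $M$ is not a root of unity of order $1,2,3,4$ or $6$. Throughout this section $m\in\cC$, and all formulas depend regularly on $m$. We set
$$\kappa=m-m^{-1},\qquad U(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad U^-(c)=\begin{pmatrix}1&0\\c&1\end{pmatrix},$$
and we use the same letters for group elements and for their images under a representation.

\subsection{A smooth component}\label{sec:component}
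Let $K_0$ be the connected sum of $2k$ copies of the right-handed trefoil. The trefoil group is generated by two meridians satisfying the braid relation, and connected sum amalgamates knot groups along a meridian. Thus
$$\pi_1(S^3-K_0)=\langle\, o,\ a_j,\ p_j\ (1\leq j\leq k)\mid oa_jo=a_joa_j,\ \ a_jp_ja_j=p_ja_jp_j\,\rangle,$$
where all the generators are meridians. We call the pair $(a_j,p_j)$ the $j$-th \emph{arm}.

If $x,y\in\operatorname{SL}_2$ have the same trace $\tau$, the Cayley--Hamilton theorem gives
$$xyx-yxy=(\tr(xy)-1)(x-y).$$
When $x=y$ we have $\tr(xy)=\tau^2-2\neq1$. Hence the scheme of pairs satisfying the braid relation is the disjoint union of $\{x=y\}$ and $\{\tr(xy)=1\}$. It follows that the equations $\tr(oa_j)=\tr(a_jp_j)=1$ define an open and closed subscheme
$$T\subset\X^\tau(K_0).$$
Normalizing $o=\diag(m,m^{-1})$, we get $T=\cA^k/D$, where
$$\cA=\{(a,p)\in\operatorname{SL}_2\times\operatorname{SL}_2\mid\tr a=\tr p=\tau,\ \ \tr(oa)=\tr(ap)=1\}.$$
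The conditions on $a$ say that
\begin{equation}\label{eq:a}
a=\begin{pmatrix}-1/(M\kappa)&a_{12}\\a_{21}&M/\kappa\end{pmatrix},\qquad a_{12}a_{21}=\frac{3-\tau^2}{\tau^2-4}\neq0.
\end{equation}
So $a$ ranges over a smooth conic. Since $a$ is conjugate to $o$, the same is true of $p$ once $a$ is given, and $\cA$ is a smooth surface. By \eqref{eq:a}, the group $D/\{\pm1\}$ acts freely on $\cA$, and $o$ and $a$ have no common eigenvector. We conclude that $T$ is smooth and consists of irreducible characters.

\subsection{Producing unipotent elements}
On $\cA$, consider the words
$$A=op,\qquad A'=oAo^{-1},\qquad\Delta=oao,\qquad\delta=AA'(A'A)^{-1}\Delta.$$
Let $\cA^+$ and $\cA^-$ be the loci where $A$ has the form $U(b)$ and $U^-(c)$, respectively.

\begin{lemma}\label{lem:arm}
The loci $\cA^\pm$ are closed curves in $\cA$, identified with $\C^*$ by the coordinates $b$ and $c$, respectively. The function $\tr\delta$ vanishes to exactly first order along each of them.
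\end{lemma}

\begin{proof}
Conjugating by an antidiagonal matrix and replacing $m$ by $m^{-1}$ exchanges the two cases, so we treat $\cA^+$. If $p=o^{-1}U(b)$, then $\tr(ap)=\tr(ao^{-1})+a_{21}b/m$. Since $\tr(ao^{-1})=\tau^2-1$, the condition $\tr(ap)=1$ reads
\begin{equation}\label{eq:ab}
a_{21}\,b=m(2-\tau^2)=-m(M+M^{-1})\neq0.
\end{equation}
Thus $b\neq0$, and $b$ determines $a$. This proves the first claim.

Near $\cA^+$, write $A=\left(\begin{smallmatrix}\alpha&b\\c&\alpha'\end{smallmatrix}\right)$. The equations $\tr(o^{-1}A)=\tau$ and $\det A=1$ become
$$(\alpha-1)+M(\alpha'-1)=0,\qquad\alpha\alpha'=1+bc.$$
Together with \eqref{eq:a} and \eqref{eq:ab}, they show that $c=0$ defines $\cA^+$ locally as a reduced curve. They also give
$$\alpha-\alpha'=\frac{M+1}{M-1}\,bc+O(c^2).$$
Direct multiplication yields
$$AA'-A'A=\begin{pmatrix}(M^{-1}-M)\,bc&(M-1)(\alpha-\alpha')\,b\\(1-M^{-1})(\alpha-\alpha')\,c&(M-M^{-1})\,bc\end{pmatrix}.$$
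Since $A'A=U((M+1)b)+O(c)$, we obtain
$$AA'(A'A)^{-1}=1+(M+1)\,bc\begin{pmatrix}M^{-1}-1&(1+M-M^{-1})\,b\\0&1-M^{-1}\end{pmatrix}+O(c^2).$$
By \eqref{eq:a}, the matrix $\Delta=\left(\begin{smallmatrix}-1/\kappa&a_{12}\\a_{21}&1/\kappa\end{smallmatrix}\right)$ is traceless on all of $\cA$. Using \eqref{eq:ab} and $(1-M^{-1})/\kappa=1/m$, we find
\begin{align*}
\tr\delta&=(M+1)\,bc\,\Bigl(\frac2m-m(M+M^{-1})(1+M-M^{-1})\Bigr)+O(c^2)\\
&=-\frac{(M+1)^2(M^3-1)}{m^3}\,bc+O(c^2).
\end{align*}
The coefficient of $c$ is nonzero, because $m\in\cC$ and $b\neq0$.
\end{proof}

\subsection{Laurent polynomials as traces}
For $N\geq1$, let $\cP_N$ be the $\Z[z_1^{\pm2},\dots,z_N^{\pm2}]$-submodule of $\Z[z_1^{\pm1},\dots,z_N^{\pm1}]$ generated by $1,z_1,\dots,z_N$.

\begin{proposition}\label{prop:torus}
Let $k=2N+2$. There is a finite set $\Gamma\subset\pi_1(S^3-K_0)$, and for each $f\in\cP_N$ an element $\gamma_f\in\pi_1(S^3-K_0)$, such that the following hold for all $m\in\cC$.
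\begin{enumerate}[(a)]
\item The zero scheme in $T$ of the functions $\tr\gamma$, $\gamma\in\Gamma$, has an open and closed subscheme $S\cong(\C^*)^N$, along which their differentials are linearly independent.
\item On $S$ we have $\tr\gamma_f=f$.
\end{enumerate}
\end{proposition}

\begin{proof}
Label the arms by pairs $(i,\pm)$ with $0\leq i\leq N$, and let $A_i^\pm$ and $\delta_i^\pm$ be the corresponding words. Put $W_i=A_i^+A_i^-A_i^+$, and let $\Gamma$ consist of all the $\delta_i^\pm$ and $W_i$.

By Lemma~\ref{lem:arm}, the equations $\tr\delta_i^\pm=0$ cut out transversely, as an open and closed subscheme of their zero scheme, the locus where
$$A_i^+=U(z_i),\qquad A_i^-=U^-(y_i),\qquad z_i,y_i\in\C^*.$$
On this locus $\tr W_i=2+2z_iy_i$. So the equations $\tr W_i=0$ transversely impose $y_i=-z_i^{-1}$. We use the action of $D$ to set $z_0=1$. The remaining coordinates $z_1,\dots,z_N$ parametrize the required torus $S$.

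On $S$ we have
$$W_i=\begin{pmatrix}0&z_i\\-z_i^{-1}&0\end{pmatrix},\qquad W_iW_0^{-1}=\diag(z_i,z_i^{-1}).$$
Consider the set of Laurent polynomials $f$ such that $U(f)$ is the value on $S$ of a word independent of $m$. This set is an additive group containing $1,z_1,\dots,z_N$. Conjugation by $(W_iW_0^{-1})^{\pm1}$ shows that it is closed under multiplication by $z_i^{\pm2}$. Hence it contains $\cP_N$. Finally $\tr(U(f)W_0^{-1})=f$, which provides $\gamma_f$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Rewriting the equations}

\begin{lemma}\label{lem:rewrite}
In Theorems~\ref{thm:main} and \ref{thm:closed}, we may assume that $f_1,\dots,f_s\in\cP_n$.
\end{lemma}

\begin{proof}
Let $\vartheta\neq0$ generate a number field containing the coefficients of the $f_j$. Add a variable, subject to the minimal polynomial of $\vartheta$. Write the coefficients as rational polynomials in this variable, and clear denominators. Then $Z$ is the corresponding open and closed subscheme of the locus where the new variable equals $\vartheta$. So we may assume that the $f_j$ have integer coefficients.

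Next, for each $I\subset\{1,\dots,n\}$ with $|I|\geq2$, add a variable $z_I$ and the equation $z_I^2=\prod_{i\in I}z_i^2$. The branch where $z_I=\prod_{i\in I}z_i$ for all $I$ is open and closed, and isomorphic to the original torus. On it, every Laurent monomial is the square of a monomial times either $1$ or a single variable. Thus each $f_j$ can be replaced by a polynomial of the required form. The added equations have this form too.

In both steps the added equations have simple roots in the added variables, so transversality is preserved.
\end{proof}

\subsection{Knots}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume that $f_j\in\cP_n$. Let $N=2n+1$, and take $K_0$, $T$, $\Gamma$ and $S\cong(\C^*)^N$ as in Proposition~\ref{prop:torus}. The extra coordinates will be used to cancel the monodromy of the perverse sheaf.

Fix a Heegaard splitting for $K_0$. Since $T$ is smooth for every $m\in\cC$, Section~\ref{sec:clean} provides a section $\sigma_T$ that depends holomorphically on $m$. Its square roots form a double cover of $S\times\cC$. As $\cC$ is connected, the monodromy $\varepsilon_i\in\{\pm1\}$ of $\epsilon_T|_S$ around the $i$-th factor of $(\C^*)^N$ is independent of $m$.

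Among $2n+1$ signs, one can always find $n$ disjoint pairs of equal signs. After renumbering the coordinates, we may assume that $\varepsilon_i=\varepsilon_{n+i}$ for $1\leq i\leq n$. Then $\epsilon_T$ is trivial on the subtorus
$$S'=\{z_{n+i}=z_i\ \ (1\leq i\leq n),\quad z_N=1\}\cong(\C^*)^n.$$
We view $Z$ as a subscheme of $S'$. The polynomials
\begin{equation}\label{eq:list}
z_{n+i}-z_i,\qquad z_N-1,\qquad f_j(z_1,\dots,z_n)
\end{equation}
all belong to $\cP_N$. Let $\gamma_1,\dots,\gamma_r$ be the elements of $\Gamma$, together with the elements $\gamma_f$ for $f$ in \eqref{eq:list}. They do not depend on $m$.

By Proposition~\ref{prop:torus}, $Z$ is an open and closed subscheme of the zero scheme of $\tr\gamma_1,\dots,\tr\gamma_r$ in $T$, and hence in $\X^\tau(K_0)$. It consists of irreducible characters. Let $K$ be the hyperbolic knot given by Theorem~\ref{thm:twist}. Then (i) holds.

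If $Z$ is cut out transversely, the differentials of the $\tr\gamma_i$ on $T$ are independent along $Z$, and Proposition~\ref{prop:sheaf} applies. It shows that $Z$ is an open subscheme. For $\tau\in(-2,2)$, together with Lemma~\ref{lem:clean}, it gives
$$P^\bullet_\tau(K)|_Z\cong\epsilon_T|_Z[d]\cong\Z_Z[d].$$
As $Z$ is open and closed in $X^\tau_{irr}(K)$, its contribution to hypercohomology is a direct summand. This proves (ii).
\end{proof}

\subsection{Homology spheres}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
Take $K_0$ as in the previous proof, and let $Y_0$ be its $+1$ surgery. In the trefoil group with meridians $x,y$, the longitude is $((xy)^3x^{-6})^{\pm1}$, where the sign depends only on the chirality. If $\tr(xy)=1$, then $(xy)^3=-1$. Eigenvalues of longitudes multiply under connected sum. Therefore, on the smooth family formed by the schemes $T$ as $m$ varies, the longitude of $K_0$ is $\diag(m^e,m^{-e})$ with $e=\pm12k$.

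On this family, the surgery relation is the reduced equation $m^{e+1}=1$. Let $m$ be a primitive root of unity of order $|e+1|$. This order is odd and greater than $3$, so $m\in\cC$. For this value of $m$, the scheme $T$ is a smooth, open and closed subscheme of $\X(Y_0)$.

We now repeat the proof of Theorem~\ref{thm:main} for this single $m$. The signs $\varepsilon_i$ are taken to be the monodromies of $P^\bullet(Y_0)$ on $S$, and we use the closed cases of Theorem~\ref{thm:twist} and Proposition~\ref{prop:sheaf}.
\end{proof}

\subsection{The corollaries}
To pass from $\X^\tau(K)$ to $\X(K)$, we let $m$ vary. Let $\X_\cC$ be the pullback of $\X(K)$ under the \'etale map $\cC\to\C$, $m\mapsto m+m^{-1}$. Since the formulas of Section~\ref{sec:trefoils} are regular in $m$, the proof of Theorem~\ref{thm:main} gives a closed embedding $Z\times\cC\to\X_\cC$.

\begin{lemma}\label{lem:family}
After removing finitely many points from $\cC$, the underlying set of $Z\times\cC$ is open in $\X_\cC$.
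\end{lemma}

\begin{proof}
Let $W$ be an irreducible component of $\X_\cC$ not contained in $Z\times\cC$. It suffices to show that $W$ meets $Z\times\{m\}$ for only finitely many $m$. This is clear if $W$ lies in one fiber. Otherwise, the irreducible components of the fibers $W_m$ are hypersurfaces in $W$. By Theorem~\ref{thm:main}(i), any such component that meets $Z\times\{m\}$ is contained in it. The proper closed subset $W\cap(Z\times\cC)$ of $W$ contains only finitely many hypersurfaces.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:murphy}]
Embed an affine neighborhood of $x$ in some $\C^n$, over $\Qb$. Translate it by a rational vector so that no coordinate of $x$ vanishes, and let $Z$ be its intersection with $(\C^*)^n$. Now apply Theorems~\ref{thm:main} and \ref{thm:closed}, and Lemma~\ref{lem:family}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nonreduced}]
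Take $Z=\operatorname{Spec}\C[z]/((z-1)^j)$. By Lemma~\ref{lem:family}, the curve $\{1\}\times\cC$ is an irreducible component of $\X_\cC$. The local ring at its generic point surjects onto $\C(m)[z]/((z-1)^j)$, so it has length at least $j$. This length is unchanged under the \'etale map $\X_\cC\to\X(K)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:floer}]
By Jouanolou's lemma \cite{Jouanolou}, there is a smooth affine variety $V_1$ over $\Qb$ which is an affine space bundle over $V$. Let $V_2$ be the total space of the normal bundle of $V_1$ in some affine space. Then $V_2$ is smooth, affine, and homotopy equivalent to $V$. Its tangent bundle is trivial, because exact sequences of vector bundles on affine varieties split.

Embed $V_2$ in $\C^n$, with ideal $I$. The conormal module $I/I^2$ is stably free, so it becomes free after increasing $n$. Let $f_1,\dots,f_s\in I$ lift a basis. By Nakayama's lemma they generate $I$ near $V_2$. Thus $V_2$ is an open and closed subscheme of their zero scheme, and is cut out transversely.

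The intersection $C$ of $V_2$ with a large closed ball is a compact deformation retract of $V_2$. Translate the coordinates by a large integer so that $C\subset(\C^*)^n$, and let $Z=V_2\cap(\C^*)^n$. The composition
$$H^*(V_2;\Z)\to H^*(Z;\Z)\to H^*(C;\Z)$$
is an isomorphism, so $H^*(V;\Z)$ is a direct summand of $H^*(Z;\Z)$. Now apply part (ii) of Theorems~\ref{thm:main} and \ref{thm:closed}.

For the last assertion, recall that the complement of a smooth curve of degree $j$ in $\mathbb{CP}^2$ has first homology $\Z/j$. Taking $V$ to be a product of such complements, we obtain any finite Abelian group as the torsion subgroup of $H^2(V;\Z)$.
\end{proof}

\section{Unitary representations}\label{sec:unitary}

Nontrivial unipotent matrices are not unitary, so the construction of Section~\ref{sec:trefoils} does not apply to $\su$. For equations that are cut out transversely, we can use approximation instead.

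\begin{proof}[Proof of Theorem~\ref{thm:unitary}]
Let $W$ be a closed, stably parallelizable manifold, and let $k$ be a large odd integer. Let $K_0$ be the sum of $k+1$ right-handed trefoils, with group
$$\langle\, o,a_0,\dots,a_k\mid oa_jo=a_joa_j\,\rangle,$$
and let $Y_0$ be its $+1$ surgery. As in the proof of Theorem~\ref{thm:closed}, the surgery relation on the locus $\{\tr(oa_j)=1\ \text{for all } j\}$ is $m^q=1$, where $q=6(k+1)\pm1$. Choose $m=\exp(2\pi\sqrt{-1}\,j_0/q)$ with $4j_0=q\pm1$. Then $m$ has order $q>10$, and $0<|\tau|<1$.

By \eqref{eq:a}, we obtain a smooth, open and closed subscheme $T\cong(\C^*)^k$ of $\X(Y_0)$. Its unitary characters form the compact torus $(S^1)^k$. They are given by fixing $o,a_0\in\su$ and setting
$$a_j=D_ja_0D_j^{-1},\qquad D_j=\diag\bigl(e^{\sqrt{-1}\varphi_j/2},e^{-\sqrt{-1}\varphi_j/2}\bigr).$$
The elements $o$ and $a_0$ do not commute, have nonzero trace, and have order greater than $10$. By the classification of closed subgroups of $\su$, they generate a dense subgroup.

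Let $B\subset(S^1)^k$ be a small closed ball. Each element of $\pi_1(Y_0)$ defines a map $B\to\su$. Let $\mathcal G$ be the closure of the set of these maps in the Banach Lie group $C^1(B,\su)$. It contains all constant maps, and their conjugates by the maps $D_j$. By the Trotter product and commutator formulas,
$$\mathfrak l=\{\xi\in C^1(B,\mathfrak{su}(2))\mid\exp(\R\xi)\subset\mathcal G\}$$
is a closed Lie subalgebra. It is invariant under conjugation by constants, and the adjoint representation is absolutely irreducible. Hence $\mathfrak l=\mathcal F\otimes\mathfrak{su}(2)$ for a closed subspace $\mathcal F\subset C^1(B,\R)$. Taking brackets shows that $\mathcal F$ is an algebra. It contains $1$, $\cos\varphi_j$ and $\sin\varphi_j$, so $\mathcal F=C^1(B,\R)$ by the Weierstrass theorem. In particular, for any smooth function $F$ on $B$, the function $2\sin F=2\cos(\pi/2-F)$ is a $C^1$ limit of traces of group elements.

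Since $k$ is large, $W$ embeds in the interior of $B$ with a trivial tubular neighborhood $W\times D^r$. Let $F_1,\dots,F_r$ be smooth functions on $B$ extending the coordinates on the unit disk $D^r$. Choose $\gamma_i\in\pi_1(Y_0)$ with $\tr\gamma_i$ sufficiently $C^1$-close to $2\sin F_i$. The common zero set $W'$ of the $\tr\gamma_i$ in $W\times D^r$ is then cut out transversely, avoids the boundary, and is diffeomorphic to $W$.

Let $Y$ be the hyperbolic homology sphere given by Theorem~\ref{thm:twist}. The set $W'$ is open and closed among the unitary characters in $\mathscr Z$, and $\mathscr Z$ is open and closed in $X(Y)$. Hence $W'$ is a union of components of the $\su$ character variety of $Y$. By Proposition~\ref{prop:sheaf}, the scheme $\X(Y)$ is smooth and agrees with $\mathscr Z$ along $W'$, so the smooth structures agree as well.
\end{proof}

\end{document}
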